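\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath}

\def\R{{\mathbb{R}}}
\def\S{{\mathbb{S}}}
\def\X{{\mathcal{X}}}
\def\E{{\mathcal{E}}}
\def\ffi{\varphi}
\def\eps{\varepsilon}
\def\d{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\conv}{conv}
\newcommand{\norm}[1]{{\left\|{#1}\right\|}}
\newcommand{\scal}[1]{{\left\langle{#1}\right\rangle}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title[A sharp uncertainty principle for arbitrary sets]{A sharp uncertainty principle for arbitrary sets of finite measure: the Landau--Widom law as an isoperimetric inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S,\Sigma$ be arbitrary subsets of $\R^d$ of finite measure, $N=|S||\Sigma|$, and let $(\lambda_j)$ be the eigenvalues of the operator that restricts a function to $S$ and its Fourier transform to $\Sigma$. We prove that, for a large class of non-negative functions $h$,
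$$
\sum_j h(\lambda_j)\geq\bigl(\kappa_d-o(1)\bigr)N^{1-1/d}\log N\int_0^1\frac{h(t)}{t(1-t)}\d t
$$
as $N\to\infty$, uniformly in $S$ and $\Sigma$. The constant $\kappa_d$ is optimal in every dimension, and sets that approach it are almost convex. Intervals and discs are asymptotically optimal for $d=1,2$. For $d\geq3$, balls are optimal up to a factor $2/\pi$, and their exact asymptotic optimality is equivalent to Petty's conjectured inequality for projection bodies.
\end{abstract}

\maketitle

\section{Introduction}

A function and its Fourier transform cannot both be well localized. When localization means having most of the energy in a prescribed set, this principle leads to an extremal problem: among all pairs of sets of given measures, which ones allow the best concentration? Background on such questions can be found in \cite{FS,HJ}.

Let us fix the notation. All sets are measurable, $|S|$ is the Lebesgue measure of $S\subset\R^d$ and $\chi_S$ its indicator function. We write $\omega_d$ for the volume of the unit ball and
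$$
\widehat f(\xi)=\int_{\R^d}f(x)e^{-2i\pi\scal{x,\xi}}\d x.
$$
The Fourier multiplier with symbol $w$ is denoted by $w(D)$.

\medskip

\noindent{\bf Definition.}\\
{\sl Let $S,\Sigma\subset\R^d$ have finite positive measure and let $N=|S||\Sigma|$. The concentration eigenvalues $\lambda_1\geq\lambda_2\geq\cdots$ of the pair $(S,\Sigma)$ are the eigenvalues of the positive operator $T=\chi_S\,\chi_\Sigma(D)\,\chi_S$.}

\medskip

They lie in $[0,1]$ and their sum is $N$. Moreover, $\lambda_1+\cdots+\lambda_k$ is the largest total energy that $k$ orthonormal functions with spectrum in $\Sigma$ can have in $S$.

Benedicks \cite{Be} and Amrein and Berthier \cite{AB} proved that $\lambda_1<1$. For $d=1$, Nazarov \cite{Na} obtained $1-\lambda_1\geq ce^{-CN}$. Jaming \cite{Ja} extended this to $\R^d$. He conjectured that balls are essentially the extremal sets, so that $1-\lambda_1\geq ce^{-CN^{1/d}}$, and his theorem gives this bound when one of the sets is convex. For the extremal problem on the line, when one set is an interval, see \cite{DS,AS}. The difficulty with general sets is that they may be unbounded and have structure at every scale.

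The distribution of the other eigenvalues is well understood for \emph{regular} sets. For a function $h$ on $[0,1]$, put
$$
I(h)=\int_0^1\frac{h(t)}{t(1-t)}\d t.
$$
Let $K,L$ be smooth bounded domains with surface area measures $\sigma_K,\sigma_L$ on $\S^{d-1}$, and let $h$ be a polynomial with $h(0)=h(1)=0$. The eigenvalues of the pair $(K,nL)$ satisfy
\begin{equation}\label{eq:widom}
\sum_jh(\lambda_j)=\left(\frac{I(h)}{4\pi^2}\iint|\scal{u,v}|\d\sigma_K(u)\d\sigma_L(v)+o(1)\right)n^{d-1}\log n .
\end{equation}
This is due to Landau and Widom \cite{LW} for $d=1$. In higher dimension it was conjectured by Widom and proved by Sobolev \cite{So}. It extends to the entropy function, for which the left-hand side is the entanglement entropy of free fermions \cite{GK,LSS}. Non-asymptotic estimates for regular sets are given in \cite{MRS,Ku}. For lattice fermions, lower bounds of order $n^{d-1}\log n$ are known when one set is a cube of side $n$ and the other one is arbitrary but fixed \cite{FHM,FZ}.

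Our aim is to solve the extremal problem for these eigenvalue sums, to leading order and with no assumption on either set. We show that no pair of sets, however rough and however it depends on $N$, does better than \eqref{eq:widom} does for the best pair of convex bodies.

Three more notions are needed. A continuous function $h$ on $[0,1]$ is \emph{admissible} if $I(h)<\infty$ and $h(t)\geq ct(1-t)$ for some $c>0$. The distance of a set from convexity is
$$
\alpha(S)=\inf\{|S\triangle K|/|S|\,:\ K\mbox{ convex}\}.
$$
Finally, for $d\geq2$, the projection body $\Pi L$ of a convex body $L$ is the convex body with support function $u\mapsto\frac12\int|\scal{u,v}|\d\sigma_L(v)$. We set
$$
p_d=\inf_L\frac{|\Pi L|}{|L|^{d-1}}\quad(d\geq2),\qquad p_1=2,\qquad\kappa_d=\frac{p_d^{1/d}}{2\pi^2}.
$$

\medskip

\noindent{\bf Theorem.}\\
{\sl There is $c_d>0$ such that, for every admissible $h$ and all sets $S,\Sigma\subset\R^d$ of finite measure,
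$$
\sum_jh(\lambda_j)\geq\Bigl(1+c_d\max\bigl(\alpha(S),\alpha(\Sigma)\bigr)^2-o(1)\Bigr)\,\kappa_d\,I(h)\,N^{1-1/d}\log N,
$$
where $o(1)$ depends only on $d$, $h$ and $N=|S||\Sigma|$, and tends to $0$ as $N\to\infty$.

The constant $\kappa_d$ is optimal. If $h(t)/\bigl(t(1-t)\bigr)$ extends continuously to $[0,1]$, the infimum of the left-hand side over all pairs with $|S||\Sigma|=N$ is asymptotic to $\kappa_dI(h)N^{1-1/d}\log N$.}

\medskip

In the plane, $\Pi L$ is a rotation of $L-L$, so that $p_2=4$. Hence $\kappa_1=\kappa_2=\pi^{-2}$, and these values are attained by intervals and by discs. For $d\geq3$, two balls give the constant in which $p_d$ is replaced by $\omega_{d-1}^d\omega_d^{2-d}$. They are therefore asymptotically optimal if and only if this number equals $p_d$, which is the inequality conjectured by Petty \cite{Pe}. In any case $\kappa_d$ is at least $2/\pi$ times the constant of balls. This follows from Petty's inequality for the polar of $\Pi L$, Reisner's inequality for zonoids (see \cite{Sc} for both) and $d!\,\omega_d^2\leq(2\pi)^d$.

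For the entropy function $I(h)=\pi^2/3$, so the logarithmically enhanced area law is a universal lower bound, with constant $p_d^{1/d}/6$. Another choice of $h$ gives a sharp uncertainty principle for orthonormal families (Corollary \ref{cor}). We stress that the Theorem concerns the bulk of the spectrum. It does \emph{not} prove the conjecture of \cite{Ja} on $\lambda_1$, which the present method does not reach.

\medskip

In Section 2 we show that any competitive pair has bounded perimeter at almost all relevant scales, after one linear change of variables. In Section 3 we blow such sets up to half-spaces and compute the contribution of two half-spaces. The last section adds up the scales. The blow-up is in the spirit of Preiss's tangent measures \cite{Pr}, and good scales are selected as in quantitative differentiation \cite{CKN}. The link between the double integral in \eqref{eq:widom} and Petty's problem is due to Lutwak \cite{Lu}.

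\section{Regularity of competitive pairs}

\subsection{Preliminaries}\ \\
The eigenvalues do not change if $(S,\Sigma)$ is replaced by $(\Sigma,S)$, or by $(gS,{}^tg^{-1}\Sigma)$ with $g\in GL_d(\R)$. From now on we thus assume that
$$
|S|=1,\qquad\Sigma=n\Omega,\qquad|\Omega|=1,\qquad n=N^{1/d}.
$$

For a set $E$ of measure $1$, let
$$
\ffi_E(z)=|E\triangle(E+z)|,\qquad B_E(t)=\{z\,:\ \ffi_E(z)<t\}.
$$
The function $\ffi_E$ is continuous, even and subadditive. It vanishes only at $0$ and tends to $2$ at infinity. Hence, for $t\leq1$, the set $B_E(t)$ is bounded, open and symmetric. The Brunn--Minkowski inequality gives
\begin{equation}\label{eq:BM}
|B_E(2t)|\geq|B_E(t)+B_E(t)|\geq2^d|B_E(t)|.
\end{equation}
Since $1-\ffi_E(z)/2=|E\cap(E+z)|$ has integral $1$, we have $|B_E(1)|\leq2$. Therefore
\begin{equation}\label{eq:vol}
|B_E(t)|\leq2^{d+1}t^d,\qquad0<t\leq1.
\end{equation}

Let $\nu$ be the probability measure $N^{-1}|\widehat{\chi_\Sigma}(z)|^2\d z$. Its density is at most $N$. Computing the Hilbert--Schmidt norm of $(1-\chi_S)\chi_\Sigma(D)\chi_S$, we get
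\begin{equation}\label{eq:var}
\sum_j\lambda_j(1-\lambda_j)=\frac N2\int\ffi_S\d\nu,
\end{equation}
while Plancherel's formula gives
\begin{equation}\label{eq:dual}
\ffi_\Omega(\zeta)=2\int\bigl(1-\cos2\pi n\scal{z,\zeta}\bigr)\d\nu(z).
\end{equation}

We will use the stability of the Brunn--Minkowski inequality, first obtained in qualitative form by Christ \cite{Ch}.

\medskip

\noindent{\bf Theorem (Figalli--Jerison \cite{FJ}).}\\
{\sl For every $\eta>0$ there is $\delta=\delta(d,\eta)>0$ such that every bounded open set $B\subset\R^d$ with $|B+B|\leq(1+\delta)2^d|B|$ satisfies $|\conv B\setminus B|\leq\eta|B|$.}

\subsection{The Regularity Lemma}

\begin{lemma}[Regularity Lemma]\label{lem:reg}\ \\
Let $C_0>0$ and $0<\eps<1/4$. There are $C_1$ and $n_0$ with the following property. If $n\geq n_0$ and
$$
\sum_j\lambda_j(1-\lambda_j)\leq C_0n^{d-1}\log n,
$$
then there is $g\in SL_d(\R)$ such that both $E=gS$ and $E={}^tg^{-1}\Omega$ satisfy
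\begin{equation}\label{eq:reg}
\ffi_E(z)\leq C_1\max\bigl(|z|,n^{-1+\eps}\bigr),\qquad z\in\R^d.
\end{equation}
\end{lemma}

\begin{proof}
Here $c,C$ depend only on $d,C_0,\eps$, and $n$ is large. Write $B(t)=B_S(t)$. By \eqref{eq:var},
\begin{equation}\label{eq:hyp}
\int\ffi_S\d\nu\leq2C_0\frac{\log n}{n}.
\end{equation}
With $t_0=4C_0n^{-1}\log n$, Markov's inequality gives $\nu(B(t_0))\geq1/2$. Hence $|B(t_0)|\geq1/(2N)$.

\smallskip

\noindent\emph{Step 1. Most of the sets $B(t)$ are almost convex.}
Let $t$ run over the powers of $2$ in $[t_0,1/2]$. By \eqref{eq:BM} and \eqref{eq:vol}, the ratio $|B(t)|/t^d$ is non-decreasing and stays between $c(\log n)^{-d}$ and $C$. Take $\eta=2^{-d-2}$ and the corresponding $\delta$. Call $t$ \emph{convex} if $|B(2t)|\leq(1+\delta)2^d|B(t)|$. All but $O(\log\log n)$ values of $t$ are convex.

Let $t$ be convex and $K=\conv B(t)$. By the theorem above, $|K\setminus B(t)|\leq\eta|B(t)|$. If $z\in\frac12K$, then $z+\frac12K$ is contained in $K\cap(z+K)$, and its measure exceeds $2|K\setminus B(t)|$. It thus contains a point of $B(t)\cap(z+B(t))$, so that $z\in B(2t)$. Hence $\ffi_S\leq4t$ on $K$. By John's theorem there is a centered ellipsoid $\E_t$ with
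\begin{equation}\label{eq:ell}
B(t)\subset\E_t,\qquad|\E_t|\leq Ct^d,\qquad\ffi_S\leq Ct\ \mbox{ on }\E_t.
\end{equation}

\smallskip

\noindent\emph{Step 2. Passing to $\Omega$.}
Let $\norm{\cdot}_t$ be the norm with unit ball $\E_t$. If $0<\ffi_S(z)<t/2$, let $m$ be the largest integer smaller than $t/\ffi_S(z)$. Then $mz\in B(t)$, so $\norm z_t\leq1/m\leq2\ffi_S(z)/t$. Thus $\min(1,\norm z_t)\leq2\ffi_S(z)/t$ for every $z$, and summing two geometric series gives
\begin{equation}\label{eq:sum}
\sum_{t\ \mathrm{convex}}t\min\bigl(1,\norm z_t^2\bigr)\leq C\ffi_S(z).
\end{equation}
Let $t^*$ be the maximum of $\ffi_\Omega$ on $\frac1n\E_t^\circ$, where $\E_t^\circ$ is the polar ellipsoid. For $\zeta$ in this set, $|n\scal{z,\zeta}|\leq\norm z_t$. So \eqref{eq:dual} gives $t^*\leq C\int\min(1,\norm z_t^2)\d\nu$. Together with \eqref{eq:sum} and \eqref{eq:hyp}, this yields
$$
\sum_{t\ \mathrm{convex}}t\,t^*\leq C\frac{\log n}n.
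$$
Each of the intervals $[n^{-1+\eps/2},n^{-1+\eps}]$ and $[n^{-\eps},n^{-\eps/2}]$ contains at least $c\log n$ convex values. We may therefore pick $t_1$ in the first one and $t_2$ in the second one with
$$
t_i^*\leq\frac C{nt_i},\qquad i=1,2.
$$

\smallskip

\noindent\emph{Step 3. The two ellipsoids have the same shape.}
Applying \eqref{eq:vol} to $\Omega$, we get $|\E_{t_1}^\circ|\leq Cn^d(t_1^*)^d\leq Ct_1^{-d}$. Hence $ct_1^d\leq|\E_{t_1}|\leq Ct_1^d$. After applying some $g\in SL_d(\R)$, we may assume that $\E_{t_1}$ is a ball, and its radius is then comparable to $t_1$. By \eqref{eq:ell} and subadditivity, $\ffi_S(z)\leq C\max(|z|,t_1)$. This is \eqref{eq:reg} for $S$.

It follows that $B(t_2)$, and so $\E_{t_2}$, contains the ball of radius $ct_2$. As $|\E_{t_2}|\leq Ct_2^d$, this ellipsoid lies in the ball of radius $Ct_2$. Thus $\frac1n\E_{t_2}^\circ$ contains the ball of radius $c/(nt_2)$, and $\ffi_\Omega\leq C/(nt_2)$ there. Since $1/(nt_2)\leq n^{-1+\eps}$, subadditivity gives \eqref{eq:reg} for $\Omega$.
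\end{proof}

\section{Reduction to half-spaces}

\subsection{The Blow-up Lemma}\ \\
Let $G_s$ be the centered Gaussian density on $\R^d$ with covariance $s^2\,\mathrm{Id}$. The perimeter of $E$ at scale $r$ is
$$
\per_E(r)=\int|\nabla(G_r*\chi_E)|.
$$
It is non-increasing in $r$. If $E$ satisfies \eqref{eq:reg} and $r\geq n^{-1+\eps}$, then
\begin{equation}\label{eq:per}
\begin{split}
\norm{G_r*\chi_E-\chi_E}_1&\leq\int\ffi_E\,G_r\leq C_2r,\\
\per_E(r)&\leq\int\ffi_E\,|\nabla G_r|\leq C_2,
\end{split}
\end{equation}
with $C_2=C_2(d,C_1)$. We will often use that $f(1-f)\leq|f-\chi_E|$ when $0\leq f\leq1$.

Let $\X=\{w\in L^\infty(\R^d)\,:\ 0\leq w\leq1\}$, with the weak-$*$ topology. It is compact and metrizable. Let $\X_0$ be $\X$ without the constants $0$ and $1$. For $w\in\X$ we write $w_s=G_s*w$. For $u\in\S^{d-1}$ and $a\in\R$, let $e_{u,a}\in\X_0$ be the indicator function of $\{y\,:\ \scal{u,y}>a\}$.

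\medskip

\noindent{\bf Definition.}\\
{\sl The blow-up measure $m_{E,r}$ is the restriction to $\X_0$ of the image of the measure $r^{-1}\d x$ under the map $x\mapsto\chi_E(x+r\,\cdot)$.}

\medskip

We denote by $\ell_M$ the support function of a symmetric convex body $M$. The anisotropic isoperimetric inequality, in the quantitative form of \cite{FMP}, implies that every set $E$ of finite perimeter and finite positive measure satisfies
\begin{equation}\label{eq:iso}
\int_{\partial^*E}\ell_M(\mathbf n)\d\mathcal H^{d-1}\geq\bigl(1+c_d\,\alpha(E)^2\bigr)\,d\,|M|^{1/d}|E|^{1-1/d}.
\end{equation}
Here $\mathbf n$ is the unit normal and $c_d>0$ depends only on $d$. For $d=1$ this is obvious, since a set that is not an interval has at least four boundary points.

\begin{lemma}[Blow-up Lemma]\label{lem:blow}\ \\
Let $E_k$ be sets of measure $1$ and let $r_k\to0$. Assume that there is $C$ such that, for every fixed $s>0$,
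\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item $\norm{G_{sr_k}*\chi_{E_k}-\chi_{E_k}}_1\leq Csr_k$ for large $k$;
\item $\per_{E_k}(sr_k)-\per_{E_k}(r_k)\to0$.
\end{enumerate}
Let $0\leq\alpha\leq\liminf\alpha(E_k)$. Then a subsequence of $m_k=m_{E_k,r_k}$ converges vaguely on $\X_0$ to the image of $\mathrm d\sigma(u)\d a$ under $(u,a)\mapsto e_{u,a}$. Here $\sigma$ is a finite measure on $\S^{d-1}$ such that
\begin{equation}\label{eq:sigma}
\int\ell_M\d\sigma\geq(1+c_d\alpha^2)\,d\,|M|^{1/d}
\end{equation}
for every symmetric convex body $M$.
\end{lemma}

\begin{proof}
If $w=\chi_{E_k}(x+r_k\,\cdot)$, then $w_s(y)=(G_{sr_k}*\chi_{E_k})(x+r_ky)$. So (i) gives, for large $k$,
$$
\int w_1(0)\bigl(1-w_1(0)\bigr)\d m_k(w)\leq C.
$$
The integrand is continuous and positive on $\X_0$. Hence the $m_k$ are uniformly bounded on compact sets, and a subsequence converges vaguely to a measure $m$. Like each $m_k$, it is invariant under the translations $w\mapsto w(\cdot+y)$. Recall that $\int\Psi\d m\leq\liminf\int\Psi\d m_k$ for every lower semicontinuous $\Psi\geq0$.

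We apply this first to $\Psi(w)=\int G_1\,w_s(1-w_s)$. By (i), $\int\Psi\d m\leq Cs$. Letting $s\to0$ and using Fatou's lemma, we see that $m$-almost every $w$ is an indicator function.

Next, for $0<s<1$, we apply it to
$$
\Psi(w)=\int G_{\sqrt{4-s^2}}\,|\nabla w_s|-|\nabla w_2(0)|.
$$
This function is continuous by dominated convergence. It is non-negative because $\nabla w_2(0)=\int G_{\sqrt{4-s^2}}\nabla w_s$. By (ii),
$$
\int\Psi\d m_k=\per_{E_k}(sr_k)-\per_{E_k}(2r_k)\to0.
$$
So, for $m$-almost every $w$, equality holds in the triangle inequality for $s=\frac12,\frac13,\dots$. If $\nabla w_2(0)=0$, this makes $w$ a constant indicator function, which is excluded. Otherwise $\nabla w_s$ is everywhere a non-negative multiple of $u=\nabla w_2(0)/|\nabla w_2(0)|$. Then $w_s$, and hence $w$, is a non-decreasing function of $\scal{u,y}$. Thus $w=e_{u,a}$ for some $a$.

We may now view $m$ as a Radon measure on $\S^{d-1}\times\R$. It is invariant under $(u,a)\mapsto(u,a-\scal{u,y})$ for every $y$. Differentiating in $y$ gives $u_i\,\partial_am=0$ for each $i$, so $\partial_am=0$. Therefore $m=\mathrm d\sigma(u)\d a$ with $\sigma$ finite.

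It remains to prove \eqref{eq:sigma}. Take a continuous $\beta\geq0$ with compact support in $(0,1)$ and integral $1$. The function
$$
\Psi(w)=\ell_M\bigl(\nabla w_1(0)\bigr)\,\beta\bigl(w_1(0)\bigr)
$$
is continuous with compact support in $\X_0$, and $\int\Psi(e_{u,a})\d a=\ell_M(u)$. Hence $\int\Psi\d m_k\to\int\ell_M\d\sigma$. On the other hand, put $f_k=G_{r_k}*\chi_{E_k}$. By the coarea formula,
$$
\int\Psi\d m_k=\int\ell_M(\nabla f_k)\beta(f_k)\d x=\int_0^1\beta(\theta)\int_{\partial^*\{f_k>\theta\}}\ell_M(\mathbf n)\d\mathcal H^{d-1}\d\theta.
$$
By (i), $|\{f_k>\theta\}\triangle E_k|\to0$ uniformly for $\theta$ in the support of $\beta$. So \eqref{eq:sigma} follows from \eqref{eq:iso}.
\end{proof}

\begin{lemma}\label{lem:petty}\ \\
If $\sigma$ satisfies \eqref{eq:sigma}, and $\sigma'$ satisfies \eqref{eq:sigma} with $\alpha=0$, then
$$
\iint|\scal{u,v}|\d\sigma(u)\d\sigma'(v)\geq(1+c_d\alpha^2)\,2d\,p_d^{1/d}.
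$$
\end{lemma}

\begin{proof}
For $d=1$, the hypotheses say that the total masses are at least $2(1+c_1\alpha^2)$ and $2$, which is the claim.

Let $d\geq2$. We may replace $\sigma'$ by its even part. It is not carried by a hyperplane: otherwise, stretching the unit ball in the normal direction would contradict \eqref{eq:sigma}. By Minkowski's existence theorem \cite{Sc}, $\sigma'=\sigma_L$ for a symmetric convex body $L$. Then
$$
d|L|=\int\ell_L\d\sigma'\geq d|L|^{1/d},
$$
so $|L|\geq1$ and $|\Pi L|\geq p_d$. The double integral equals $2\int\ell_{\Pi L}\d\sigma$, and we apply \eqref{eq:sigma} with $M=\Pi L$.
\end{proof}

\subsection{The contribution of two half-spaces}\ \\
Fix a continuous function $h_0\geq0$ with compact support in $(0,1)$, not identically zero. Let $\gamma(y)=2^{d/4}e^{-\pi|y|^2}$ and define
$$
\Phi(w,w')=\scal{h_0\bigl(w\,w'(D)\,w\bigr)\gamma,\gamma}\geq0,\qquad w,w'\in\X.
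$$
If a sequence in $\X$ converges to an indicator function, it converges in $L^1_{\mathrm{loc}}$, so the associated multiplication operators converge strongly. The continuous functional calculus is strongly continuous on bounded sets. Hence \emph{$\Phi$ is continuous at every pair of indicator functions}.

\begin{lemma}\label{lem:model}\ \\
There are numbers $\eta_A$, tending to $0$ as $A\to\infty$, such that for all $u,v\in\S^{d-1}$,
$$
\int_{-A}^A\int_{-A}^A\Phi(e_{u,a},e_{v,b})\d a\d b\geq(1-\eta_A)\frac{I(h_0)}{4\pi^2}\,|\scal{u,v}|\,\log A^2.
$$
\end{lemma}

\begin{proof}
We may assume that $\rho=\scal{u,v}\neq0$. Write $y=sv/\rho+y'$ with $y'\perp u$. Then $\scal{u,y}=s$ and $\scal{v,D}=\rho D_s$. After this unitary change of variables, the two projections act on the variable $s$ only. They are obtained from $\chi_{\{s>0\}}$ and $\chi_{\{\rho D_s>0\}}$ by a translation by $a$ and a modulation by $\beta=b/\rho$.

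On $L^2(0,\infty)$, the operator $T_0=\chi_{\{s>0\}}\chi_{\{\rho D_s>0\}}\chi_{\{s>0\}}$ has kernel $\frac12\delta\pm\frac i{2\pi}\mathrm{p.v.}\frac1{s-s'}$, where $\pm$ is the sign of $\rho$. The Mellin transform diagonalizes it: the generalized eigenfunction $s^{-1/2+i\tau}$ has eigenvalue
$$
\lambda(\tau)=\tfrac12(1\pm\tanh\pi\tau),\qquad|\lambda'|=2\pi\lambda(1-\lambda).
$$
In the variable $\log s$, the operator $h_0(T_0)$ is thus a convolution with multiplier $h_0(\lambda(\tau))$. Let $\psi\in L^2(0,\infty)$ have Mellin transform $h_0(\lambda(\tau))^{1/2}$, and put $\psi_t(s)=t^{-1/2}\psi(s/t)$. Then
$$
\scal{h_0(T_0)f,f}=\int_0^\infty|\scal{f,\psi_t}|^2\frac{\mathrm dt}t,\qquad\norm\psi^2=\frac1{2\pi}\int_\R h_0\bigl(\lambda(\tau)\bigr)\d\tau=\frac{I(h_0)}{4\pi^2}.
$$
Keep the name $\gamma$ for the Gaussian in the new variables, and set
$$
\Theta_t(a,\beta)=\int\left|\int\gamma(s,y')e^{-2i\pi\beta s}\overline{\psi_t(s-a)}\d s\right|^2\mathrm dy'.
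$$
The integral to be estimated equals
\begin{equation}\label{eq:theta}
|\rho|\int_0^\infty\iint_{|a|\leq A,\ |\beta|\leq A/|\rho|}\Theta_t(a,\beta)\d a\d\beta\,\frac{\mathrm dt}t.
\end{equation}

By Plancherel's formula, $\Theta_t$ has total mass $\norm\psi^2$. Its marginal in $a$ is the convolution of $|\psi_t(-\,\cdot)|^2$ with the law of $Z$, where $Z$ is a centered Gaussian variable of variance $1/4\pi$. Its marginal in $\beta$ is the convolution of $|\widehat{\psi_t}(-\,\cdot)|^2$ with the law of $Z/\rho$. As $|\rho|\leq1$, the mass of $\Theta_t$ outside the rectangle in \eqref{eq:theta} is at most
$$
\int_{|s|>A/2t}|\psi|^2+\int_{|\xi|>At/2}|\widehat\psi|^2+2\norm\psi^2\,\mathbb P(|Z|>A/2).
$$
This tends to $0$ as $A\to\infty$, uniformly in $u,v$ and in $t\in[(\log A)/A,\,A/\log A]$. The measure of this interval for $\mathrm dt/t$ is $(1-o(1))\log A^2$, and the lemma follows.
\end{proof}

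\section{Conclusion}

We now prove the Theorem. Consider a sequence of pairs $(S,n\Omega)$ with $n\to\infty$, along which $\sum_jh(\lambda_j)/(n^{d-1}\log n)$ has a finite limit $\Lambda$. Exchanging the two sets and passing to a subsequence if necessary, we may assume that $\alpha(S)\geq\alpha(\Omega)$ and that $\alpha(S)\to\alpha$. Since $N^{1-1/d}\log N=d\,n^{d-1}\log n$, the lower bound amounts to
\begin{equation}\label{eq:goal}
\Lambda\geq W\,\frac{I(h)}{4\pi^2},\qquad\mbox{where }W=(1+c_d\alpha^2)\,2d\,p_d^{1/d}.
\end{equation}

Fix $0<\eps<1/4$. As $h(t)\geq ct(1-t)$, the Regularity Lemma applies. We may thus assume that $S$ and $\Omega$ satisfy \eqref{eq:reg}, and therefore \eqref{eq:per}. Fix also $h_0\leq h$ as in Section 3.2, and put $F=h_0(T)$. Finally, fix a large number $A\geq2$. In what follows, $C$ does not depend on $A$ or on $n$.

\medskip

\noindent\emph{Good scales.}
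Let
$$
r_j=n^{-1+2\eps}A^{2j},\qquad r_j'=\frac1{nr_j},
$$
for those integers $j\geq0$ for which $r_j\leq n^{-2\eps}$. Their number is
$$
J=\bigl(1-4\eps+o(1)\bigr)\frac{\log n}{\log A^2},
$$
and both $r_j$ and $r_j'$ lie in $[n^{-1+2\eps},n^{-2\eps}]$. Call $j$ \emph{good} if
$$
\per_S(r_j/\log n)-\per_S(r_j\log n)\leq(\log n)^{-1/2}
$$
and if the same holds for $\Omega$ and $r_j'$. Each point lies in $O(\log\log n)$ of the intervals $[r_j/\log n,\,r_j\log n]$. On their union, $\per_S$ is monotone and bounded by $C_2$. The sum over $j$ of the differences above is therefore $O(\log\log n)$, and the same is true for $\Omega$. Hence all but $o(J)$ indices are good.

\medskip

\noindent\emph{One scale.}
Set
\begin{align*}
U_j&=\{x\,:\ \tfrac1{10}<G_{Ar_j}*\chi_S(x)<\tfrac9{10}\},\\
U_j'&=\{\zeta\,:\ \tfrac1{10}<G_{Ar_j'}*\chi_\Omega(\zeta)<\tfrac9{10}\}.
\end{align*}
By \eqref{eq:per}, $|U_j|\leq CAr_j$ and $|U_j'|\leq CAr_j'$. Consider the coherent states
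$$
\gamma^j_{x,\xi}(y)=r_j^{-d/2}e^{2i\pi\scal{\xi,y}}\gamma\bigl((y-x)/r_j\bigr)
$$
and the trace class operators
$$
\Gamma_j=\int_{U_j}\int_{nU_j'}\scal{\,\cdot\,,\gamma^j_{x,\xi}}\gamma^j_{x,\xi}\d\xi\d x.
$$
The same integral over the whole of $\R^{2d}$ is the identity, so $0\leq\Gamma_j\leq1$. A translation, a modulation and a dilation show that
$$
\scal{F\gamma^j_{x,n\zeta},\gamma^j_{x,n\zeta}}=\Phi\bigl(\chi_S(x+r_j\,\cdot),\,\chi_\Omega(\zeta+r_j'\,\cdot)\bigr).
$$
Let $\mathcal O=\{w\,:\ \frac1{10}<w_A(0)<\frac9{10}\}$. This is an open subset of $\X_0$, and it contains $e_{u,a}$ whenever $|a|\leq A$. Since $n^dr_jr_j'=n^{d-1}$, we have
$$
\tr(F\Gamma_j)=n^{d-1}\iint_{\mathcal O\times\mathcal O}\Phi\d m_{S,r_j}\d m_{\Omega,r_j'}.
$$

Now choose any good index $j=j(n)$ for each $n$. The hypotheses of the Blow-up Lemma hold for $(S,r_j)$ and for $(\Omega,r_j')$. Every subsequence thus has a further subsequence along which both blow-up measures converge, with associated measures $\sigma$ and $\sigma'$. The lower semicontinuous envelope of $\Phi$ coincides with $\Phi$ at pairs of half-spaces. Along this subsequence, we therefore get
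$$
\liminf\frac{\tr(F\Gamma_j)}{n^{d-1}}\geq\iint\int_{-A}^A\int_{-A}^A\Phi(e_{u,a},e_{v,b})\d a\d b\d\sigma(u)\d\sigma'(v).
$$
By Lemmas \ref{lem:model} and \ref{lem:petty}, the right-hand side is at least $(1-\eta_A)W\frac{I(h_0)}{4\pi^2}\log A^2$. This applies in particular to the good index for which $\tr(F\Gamma_j)$ is smallest. With $\Gamma=\sum_j\Gamma_j$, we conclude that
\begin{equation}\label{eq:lower}
\liminf\frac{\tr(F\Gamma)}{n^{d-1}\log n}\geq(1-4\eps)(1-\eta_A)\,W\,\frac{I(h_0)}{4\pi^2}.
\end{equation}

\medskip

\noindent\emph{Different scales are almost orthogonal.}
Extending the integration in $\xi$ to $\R^d$, we see that $\Gamma_i$ is at most the multiplication operator by a non-negative function of integral $|U_i|$. In the same way, $\Gamma_j$ is at most a Fourier multiplier whose symbol is non-negative and has integral $n^d|U_j'|$. Hence, for $i<j$,
$$
\tr(\Gamma_i\Gamma_j)\leq n^d|U_i||U_j'|\leq Cn^{d-1}A^{2-2(j-i)},
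$$
and so $\sum_{i\neq j}\tr(\Gamma_i\Gamma_j)\leq Cn^{d-1}J$.

The operator $\Gamma$ has the same non-zero eigenvalues as the block matrix $(\Gamma_i^{1/2}\Gamma_j^{1/2})_{i,j}$. This matrix is at most $1+R$, where $R$ is its off-diagonal part, and $\tr R^2=\sum_{i\neq j}\tr(\Gamma_i\Gamma_j)$. Let $\delta>0$. The min-max principle and the inequality $(x-\delta)_+\leq x^2/4\delta$ give
$$
\tr(\Gamma-1-\delta)_+\leq\tr(R-\delta)_+\leq\frac{Cn^{d-1}J}\delta.
$$
As $\Gamma\leq1+\delta+(\Gamma-1-\delta)_+$ and $0\leq F\leq\max h$, it follows that
$$
\tr(F\Gamma)\leq(1+\delta)\sum_jh(\lambda_j)+\frac{Cn^{d-1}J}\delta.
$$
Comparing with \eqref{eq:lower}, we obtain
$$
(1+\delta)\Lambda+\frac C{\delta\log A}\geq(1-4\eps)(1-\eta_A)\,W\,\frac{I(h_0)}{4\pi^2}.
$$
We let $A\to\infty$, then $\delta\to0$, then $\eps\to0$, and finally we let $h_0$ increase to $h$. This gives \eqref{eq:goal}.

\medskip

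\noindent\emph{Optimality.}
Formula \eqref{eq:widom} extends from polynomials to every $h$ for which $h(t)/\bigl(t(1-t)\bigr)$ extends continuously to $[0,1]$, by uniform approximation of this quotient. For $d=1$, two intervals give the value $4=2p_1$ for the double integral.

For $d\geq2$, let $K$ and $L$ be convex bodies of volume $1$. The double integral is $2\int\ell_{\Pi L}\d\sigma_K$, which equals $2d|\Pi L|^{1/d}$ when $K$ is a dilate of $\Pi L$. It depends continuously on $K$ and $L$. So there are smooth convex bodies of volume $1$ for which it is as close to $2d\,p_d^{1/d}$ as we wish. The pairs $(K,nL)$ then show that $\kappa_d$ cannot be improved. \hfill$\Box$

\medskip

We end with the consequence for orthonormal families. It gives the least possible energy that about $|S||\Sigma|$ orthonormal functions must leave outside $S$.

\begin{corollary}\label{cor}\ \\
Fix $\tau\in\R$. Let $S,\Sigma\subset\R^d$ have finite measure, and put $N=|S||\Sigma|$ and $\Delta=\kappa_dN^{1-1/d}\log N$. If $k\geq N+\tau\Delta$ and $f_1,\dots,f_k\in L^2(\R^d)$ are orthonormal with spectrum in $\Sigma$, then
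$$
\sum_{j=1}^k\int_{\R^d\setminus S}|f_j(x)|^2\d x\geq\bigl(\log(1+e^\tau)-o(1)\bigr)\Delta
$$
as $N\to\infty$, uniformly in $S$ and $\Sigma$. The constant $\log(1+e^\tau)$ is optimal.
\end{corollary}

\begin{proof}
For $\theta\in[0,1]$, let
$$
h_\theta(t)=(1-\theta)t-(t-\theta)_+=\min\bigl((1-\theta)t,\ \theta(1-t)\bigr).
$$
Then $I(h_\theta)=-\theta\log\theta-(1-\theta)\log(1-\theta)$, and $h_\theta$ is admissible for $0<\theta<1$. We have
$$
\lambda_1+\cdots+\lambda_k=\min_\theta\Bigl(k\theta+\sum_j(\lambda_j-\theta)_+\Bigr).
$$
So the infimum of the left-hand side of the corollary, over all orthonormal families, is
$$
\max_\theta\Bigl((1-\theta)(k-N)+\sum_jh_\theta(\lambda_j)\Bigr).
$$
Now $(1-\theta)\tau+I(h_\theta)$ attains its maximum $\log(1+e^\tau)$ at $\theta=1/(1+e^\tau)$. The inequality follows from the Theorem applied with this $\theta$.

For optimality, take $k=\lceil N+\tau\Delta\rceil$ and the pairs $(K,nL)$ above. The functions $\theta\mapsto\Delta^{-1}\sum_jh_\theta(\lambda_j)$ are concave. They converge pointwise on $[0,1]$ to a multiple of $I(h_\theta)$, with a factor as close to $1$ as we wish. By concavity, the maxima converge as well.
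\end{proof}

\end{document}
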